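# Inside the bulk: the real non-backtracking spectrum and the optimal Bethe–Hessian in sparse block models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the negative spectrum of the Bethe–Hessian $H(t)$ of the degree-corrected stochastic block model at constant average degree. This includes the range of $t$ inside the bulk of the non-backtracking matrix. We prove the conjecture of Dall'Amico, Couillet and Tremblay that each nontrivial informative outlier of the non-backtracking matrix has a real partner inside the bulk. We compute the overlap of its eigenvector with the communities and show that it is optimal among local spectral methods. We also find the sharp threshold of regularized spectral clustering. The proof is a cavity argument for spectral projections and does not use the trace method.

## 1. Introduction

### 1.1 The model

Fix a probability vector $\pi$ on $[r]$ with positive entries, and a symmetric nonnegative matrix $P$ with $\sum_bP_{ab}\pi_b=d$ for every $a$. Fix a random weight $\theta$, bounded away from $0$ and $\infty$, with $\mathbb E\theta=1$. Each $u\in[n]$ receives a label $\sigma_u\sim\pi$ and a weight $\theta_u$, all independent. The graph $G$ contains each edge $uv$ independently with probability
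$$p_{uv}=\theta_u\theta_vP_{\sigma_u\sigma_v}/n .$$
The ordinary block model is the case $\theta\equiv1$. We assume $\bar d:=d\,\mathbb E\theta^2>1$.

The local limit of $G$ is a tree $\mathcal T$. Its root has weight $\theta$, and a vertex of weight $\theta$ has Poisson$(d\theta)$ children with independent size-biased weights. Given the weighted tree, the labels form a stationary Markov chain with transition matrix $P_{ab}\pi_b/d$.

Let $\mu_i$ be the eigenvalues of $P\operatorname{diag}(\pi)$, with $\pi$-orthonormal eigenvectors $\phi_i$, where $\mu_1=d$ and $\phi_1=1$. Put $\alpha_i=\mu_i/d\in[-1,1]$. The index $i$ is *informative* if $\alpha_i^2\bar d>1$, which is the Kesten–Stigum condition.

Let $\varphi_i(u)=n^{-1/2}\phi_i(\sigma_u)$ and $\mathcal I_i=\{j:\alpha_j=\alpha_i\}$. Let $\Phi_i$ be the matrix with columns $\varphi_j$, $j\in\mathcal I_i$. The *overlap* of a vector $x$ is
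$$\mathrm{ov}_i(x)=\|\Phi_i^\top x\|^2/\|x\|^2 .$$

Write $A$, $D$, $B$ for the adjacency, degree and non-backtracking matrices. The Bethe–Hessian is $H(t)=(t^2-1)I+D-tA$. The Ihara–Bass formula reads $\det(tI-B)=(t^2-1)^{|E|-n}\det H(t)$. "Whp" means with probability tending to one, and limits of random variables are in probability.

### 1.2 Previous results

**Outside the bulk.** The matrix $B$ has an eigenvalue near $\alpha_i\bar d$ for each informative $i$, and its other eigenvalues have modulus at most $\sqrt{\bar d}+o(1)$ [BLM, GLM, SM].

Saade, Krzakala and Zdeborová [SKZ] conjectured that $H(\pm\sqrt{\bar d})$ reaches the Kesten–Stigum threshold. For $\theta\equiv1$, Stephan and Zhu [SZ] counted its negative outliers when $d\ge2$ and proved recovery for large $d$. Dong and McKenzie extended the count [DM1] and recovery [DM2] to all $d>1$. These proofs exclude spurious eigenvalues through the bound on the bulk of $B$, so they need $|t|\ge\sqrt d$.

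**Inside the bulk.** Dall'Amico, Couillet and Tremblay [DCT1, DCT2] predicted, from heuristics and simulations, that:

- $B$ has a real eigenvalue near $1/\alpha_i$, inside its bulk;
- the uninformative eigenvalues of $H(t)$ are strictly positive for $|t|>1$, $|t|\neq\sqrt{\bar d}$;
- $t=1/\alpha_i$ is the right parameter for clustering;
- a suitably regularized Laplacian reaches the threshold.

Coste and Zhu [CZ] proved that this "insider" eigenvalue exists when $d\gg\log n$. They left open its existence at constant degree and its usefulness for reconstruction. For regularized Laplacians, the guarantees in [QR, LLV] require a large signal-to-noise ratio.

### 1.3 New results

**Theorem 1 (real spectrum of $B$).** For every small $\varepsilon>0$ there is $c>0$ such that the following holds whp. The real eigenvalues $t$ of $B$ with $|t|\ge1+\varepsilon$ and $\big||t|-\sqrt{\bar d}\big|\ge\varepsilon$, listed with algebraic multiplicity, are exactly:

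- $\alpha_i\bar d+O(n^{-c})$, one for each informative $i$;
- $1/\alpha_i+O(n^{-c})$, one for each informative $i$ with $|\alpha_i|<1$.

Uniformly over the eigenvalues $t$ near $1/\alpha_i$ and nonzero $x\in\ker H(t)$,
$$\mathrm{ov}_i(x)\to q_i:=\mathbb E\,\frac{\mathcal C_i}{\mathcal C_i+\alpha_i^{-2}-1}>0 .$$
Here $\mathcal C_i$ is the effective conductance from the root of $\mathcal T$ to infinity, when edges between generations $k$ and $k+1$ have conductance $\alpha_i^{2k}$.

Section 2 constructs a continuous function $\lambda(t,s)$ for $|t|>1$, $s\ge0$. It decreases strictly to $0$ in $s$, and $\lambda(t,0)=\min(t^2,\bar d)$. Put
$$\mathcal P=\{|t|>1,\ s\ge0\}\setminus\{(\pm\sqrt{\bar d},0)\},\qquad \mathcal Z_i=\{(t,s)\in\mathcal P:\alpha_i\lambda(t,s)=t\}.$$

**Theorem 2 (phase diagram).**

(a) Fix a compact subset of $\mathcal P\setminus\bigcup_i\mathcal Z_i$. Whp, for all $(t,s)$ in it, $H(t)+sI$ is invertible and has exactly $\#\{i:\alpha_i\lambda(t,s)/t>1\}$ negative eigenvalues.

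(b) Suppose $(H(t_n)+s_nI)x=0$ and $x\ne0$, where the random pair $(t_n,s_n)\in\mathbb R^2$ converges to $(t,s)\in\mathcal P$. If $(t,s)\notin\mathcal Z_i$, then $\mathrm{ov}_i(x)\to0$. If $(t,s)\in\mathcal Z_i$ and $s>0$, then whp $\mathrm{ov}_i(x)$ exceeds a positive constant.

Thus, for all but finitely many fixed $|t|>1$, the matrix $H(t)$ has one negative eigenvalue for each $i$ with $\alpha_it>0$ and $|\alpha_i|^{-1}<|t|<|\alpha_i|\bar d$. All its other eigenvalues are strictly positive. Taking $t=\pm\sqrt{\bar d}$ and $s>0$ extends the outlier count and positive overlap of [DM1, DM2] to degree-corrected models.

**Corollary 3 (regularized spectral clustering).** Fix $\tau>0$, and put $t_\tau=\sqrt{1+\tau}$ and $L_\tau=(D+\tau I)^{-1}A$. For small $\varepsilon>0$, whp $L_\tau$ has one eigenvalue of modulus above $1/t_\tau+\varepsilon$ for each $i$ with
$$|\alpha_i|^{-1}<t_\tau<|\alpha_i|\bar d,$$
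and no others. The corresponding eigenvectors have $\mathrm{ov}_i$ bounded below.

Conversely, suppose $t_\tau\ne\sqrt{\bar d}$ and $t_\tau\notin[|\alpha_i|^{-1},|\alpha_i|\bar d]$. Then for each fixed $k$, the eigenvectors of the $k$ largest and $k$ smallest eigenvalues have $\mathrm{ov}_i\to0$.

So $\tau=\bar d-1$ is the unique choice that works for every informative signal. For $\theta\equiv1$, the customary choice $\tau=d$ has threshold $\mu_i^2=d+1$ instead of $\mu_i^2=d$.

A *local rule* assigns a matrix $L$ of uniformly bounded norm to every locally finite graph. For some fixed $R$, the entry $L_{uv}$ must vanish when $\operatorname{dist}(u,v)>R$, and otherwise depend only on the isomorphism type of the $R$-ball around $u$ with $u,v$ marked.

**Theorem 4 (optimality).** Let $i$ be informative with $|\alpha_i|<1$. Let $L,J$ be local rules with $L$ symmetric, and let $E_0$ not be an atom of the limiting eigenvalue distribution of $L$. If unit vectors $y$ satisfy $\|(L-E_0)y\|\to0$ and $\|Jy\|\ge c>0$ whp, then
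$$\mathrm{ov}_i(Jy)\le q_i+o(1).$$
The same bound holds for every vector $x$ as in Theorem 2(b). For $\theta\equiv1$ we have $q_i>1-d/\mu_i^2$.

The number $1-d/\mu_i^2$ is the limiting overlap of the usual non-backtracking eigenvector [SZ, Appendix A]. The insider is therefore strictly better.

Positive overlap with $\alpha_i\ne1$ gives weak recovery by standard rounding. Clip the entries of $\sqrt n\,x/\|x\|$ at a large constant level $R$, obtaining $\tilde x$, and select $u$ with probability $\frac12+\tilde x_u/2R$. Clipping changes the normalized inner products with the $\varphi_j$ by $O(1/R)$. So the selected set meets two communities in different proportions.

**Scope.** We make no claim about non-real eigenvalues, or about shrinking windows around $\pm1$ and $\pm\sqrt{\bar d}$. At $\pm\sqrt{\bar d}$, simulations reported in [DM1] suggest that additional negative eigenvalues do occur.

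### 1.4 Method

For $M=H(t)+sI$ and small $w$, the matrix $F=e^{-|M|/w}$ detects near-null vectors of $M$. We show that when an edge is added, the columns of $F$ obey the linearized cavity equations. Averaging over the edge gives a linear equation for their means and a contraction for their second moments. If the linear equation is invertible, these force $F\approx0$.

The tree recursion and its linearization go back to [AAT]. The same tree weights appear in [DM2] for $t\ge\sqrt d$. Comparison under local resampling is in the spirit of [BHY], and the link between conductance and linear estimators is from [EKPS].

## 2. The limiting tree

Throughout, $\gamma=t^2-1$ and $M=H(t)+sI$. We fix a compact set $\mathcal K\subset\mathcal P$. Implicit constants depend only on the model and $\mathcal K$.

### 2.1 The cavity recursion

Let $\mathsf c(y)=y/(t^2+y)$. On a tree with root $o$, set $c_u^{(0)}=1$ and
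$$C_u^{(k)}=s+\sum_{v\text{ child of }u}c_v^{(k-1)},\qquad c_u^{(k)}=\mathsf c(C_u^{(k)}),\qquad z_u^{(k)}=\frac{1-c_u^{(k)}}t. \tag{1}$$
Then $C_u^{(k)}$ is nonincreasing in $k$ and in $t^2$, and increasing in $s$. Write $C_u,c_u,z_u$ for the limits as $k\to\infty$. We have $|z_u^{(k)}|\le|z_u|\le1/|t|$.

Define the *Green vector* by $g^{(k)}(o)=1/(\gamma+C_o^{(k)})$ and
$$g^{(k)}(v)=z_v^{(k-|v|)}g^{(k)}(\text{parent of }v),\qquad 1\le|v|\le k.$$
It vanishes on generation $k$, and we extend it by zero. By (1), $Mg^{(k)}-e_o$ is supported on generation $k$, where it equals $-t\,g^{(k)}(\text{parent})$.

For $j\le k$ put
$$S_j^{(k)}=\sum_{|v|=j}\ \prod_{u\text{ strict ancestor of }v}\big(z_u^{(k-|u|)}\big)^2 .$$
Then
$$\|g^{(k)}\|^2\lesssim\sum_{j\le k}S^{(k)}_j,\qquad \|Mg^{(k)}-e_o\|^2\lesssim S_k^{(k)},\qquad 0\le c_o^{(k-1)}-c_o^{(k)}\le S_{k-1}^{(k)}. \tag{2}$$
The last bound follows by induction from $\mathsf c(y)-\mathsf c(y')=t^2(y-y')/((t^2+y)(t^2+y'))$.

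On $\mathcal T$, write $\theta,C,c,z$ for the values at the root. Given $\theta$, the subtrees of the children form a Poisson process of intensity $d\theta\,\mathbb P^*$, where $\mathbb E^*[\,\cdot\,]=\mathbb E[\theta\,\cdot\,]$.

For $s=0$, the series and parallel laws show that $C$ is the effective conductance to infinity with edge conductances $t^{-2k}$. Lyons [Ly] proved that on a Galton–Watson tree of mean $\bar d$, this is almost surely positive on survival when $t^2<\bar d$. If $t^2\ge\bar d$, then $C=0$ almost surely. Indeed, $\mathbb E^*c\le t^{-2}\mathbb E^*C=\bar d\,t^{-2}\mathbb E^*c$, and the inequality is strict unless $C=0$ almost surely.

### 2.2 The transfer operator

Let $\mathcal H=L^2((0,\infty),e^{-\gamma\rho}d\rho)$, with inner product $\langle\cdot,\cdot\rangle$. Define
$$Kf(\rho)=t^2e^{-\rho}\int_0^\infty\sum_{j\ge0}\frac{(t^2\rho\rho')^j}{j!^2}\,e^{-t^2\rho'}f(\rho')\,d\rho' .$$
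This Markov operator draws $j\sim\text{Poisson}(\rho)$ and then $\rho'\sim\text{Gamma}(j+1,\text{rate }t^2)$. Hence
$$Ke^{-y\rho}=(1-\mathsf c(y))e^{-\mathsf c(y)\rho},\qquad \langle e^{-y\rho},1\rangle=\frac1{\gamma+y}. \tag{3}$$

After conjugation by $e^{-\gamma\rho/2}$, the operator $K$ has a symmetric, strictly positive, positive semidefinite kernel on $L^2(d\rho)$. This kernel is at most $t^2e^{-(|t|-1)^2(\rho+\rho')/2}$, so $K$ is Hilbert–Schmidt. Continuity in $t$ is always understood after this conjugation. Since $K\rho^j$ is a polynomial with leading term $t^{-2j}\rho^j$, the eigenvalues of $K$ are $t^{-2j}$, $j\ge0$.

Define functions of $\rho$ by
$$U_j=\mathbb E[\theta^je^{-C\rho}],\qquad W=dU_2,\qquad \Psi=\mathbb E^*[1-e^{-c\rho}],\qquad\psi=\Psi'=\mathbb E^*[ce^{-c\rho}].$$
The Poisson formula gives $U_j=e^{-s\rho}\,\mathbb E[\theta^je^{-d\theta\Psi}]$. Together with (3) and $C(1-c)=t^2c$, this yields
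$$-U_j'=sU_j+dU_{j+1}\psi,\qquad K(1-U_1)=\Psi+\psi,\qquad t^2\psi=K(W\psi)+sKU_1. \tag{4}$$

Let $\lambda=\lambda(t,s)$ and $\lambda_2$ be the two largest eigenvalues of $T=W^{1/2}KW^{1/2}$. The kernel is strictly positive, so $\lambda$ is simple and has a positive eigenfunction.

Second moments will be governed by the operator
$$\mathcal Sh(y)=\frac{t^2}{(t^2+y)^2}\,d\,\mathbb E\big[\theta^2h(C+\mathsf c(y))\big].$$

**Lemma 5.** There is $\kappa\in(\max_{\mathcal K}t^{-2},1)$ with the following property. For each $(t,s)\in\mathcal K$ there is a function $h(y)=\langle e^{-y\rho},\omega\rangle$, with $0\le\omega\le t^2$, such that $h(y)\asymp(1+y)^{-2}$ and $\mathcal Sh\le\kappa h$ on $[0,\infty)$.

*Proof.* It suffices to work near one point of $\mathcal K$. Suppose $e^{-\rho}\le\omega_0\le1$ and $K(W\omega_0)\le\kappa_0t^2\omega_0$. Put $h_0(y)=\langle e^{-y\rho},\omega_0\rangle\asymp(1+y)^{-1}$ and $h=(1-\mathsf c)h_0$. Multiplying Laplace transforms shows that $h$ has the required form, with $\omega(\rho)=t^2\int_0^\rho e^{-\rho'}\omega_0(\rho-\rho')\,d\rho'$. By (3),
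$$\mathcal Sh_0(y)=\frac{(1-\mathsf c(y))^2}{t^2}\langle e^{-\mathsf c(y)\rho},W\omega_0\rangle=\frac{1-\mathsf c(y)}{t^2}\langle e^{-y\rho},K(W\omega_0)\rangle\le\kappa_0h(y).$$
Also $\mathcal S(\mathsf ch_0)\ge c_1\mathbb E[c/(1+C)]\,h$ for a constant $c_1>0$. Hence
$$\mathcal Sh\le\big(\kappa_0-c_1\mathbb E[c/(1+C)]\big)h .$$

If $t^2>\bar d$, take $\omega_0=1$ and $\kappa_0=\bar d/t^2$. Otherwise $s>0$ or $t^2<\bar d$. Then take $\omega_0=\psi/\psi(0)$ and $\kappa_0=1$, using (4). In this case $\mathbb E[c/(1+C)]$ is locally bounded below, because $c$ is monotone in the parameters and $C\le s+\deg o$. ∎

**Lemma 6.** On $\mathcal T$, for each integer $p\ge1$, we have $\mathbb E(S_j^{(k)})^p\lesssim_p\kappa^{pj}$. Consequently $\mathbb E|C^{(k)}-C|\lesssim\kappa^k$.

*Proof.* Define $S_j\ge S_j^{(k)}$ using the limiting $z_u$. Then $S_j=z^2Y_j$, where $Y_j=\sum_vS_{j-1}(v)$ is a sum over the children of the root. Put $a_j=\mathbb E^*[h(C)Y_j^p]$. Since $z^{2p}\lesssim h(C)$, we have $\mathbb E^*S_j^p\lesssim a_j$.

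Expand $Y_j^p$ and apply the Mecke formula to the children. For $j\geq2$, the terms involving a single child contribute
$$\mathbb E^*[z^{2p-2}\mathcal Sh(C)Y_{j-1}^p]\le t^{2-2p}\kappa\,a_{j-1}.$$
This settles $p=1$. For $p\ge2$, the other terms are bounded by products of lower moments, so they are $O(\kappa^{pj})$ by induction on $p$. Since $t^{2-2p}\kappa<\kappa^p$, we get $a_j=O(\kappa^{pj})$. The last claim follows from (2). ∎

The next lemma ensures that each $\alpha_i$ produces at most one negative eigenvalue.

**Lemma 7.** The function $\lambda$ is continuous, decreases strictly to $0$ in $s$, and satisfies $\lambda(t,0)=\min(t^2,\bar d)$. Moreover $\lambda_2\le1$.

*Proof.* By Lemma 6, each $U_j(\rho)$ is continuous on $\mathcal P$. It is also continuous at $(\pm\sqrt{\bar d},0)$, because $0\le C\le C^{(k)}$ everywhere and $C^{(k)}\downarrow0$ at these points. By dominated convergence, $T$ is continuous in Hilbert–Schmidt norm.

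The function $W\le\bar de^{-s\rho}$ decreases strictly in $s$, and $T$ has the same nonzero spectrum as $K^{1/2}WK^{1/2}$. So $\lambda$ decreases strictly to $0$, and $\lambda_2$ is nonincreasing. It remains to treat $s=0$. If $t^2\ge\bar d$, then $T=\bar dK$ and we are done.

Let $t^2<\bar d$. By (4), $K(W\psi)=t^2\psi$ with $\psi>0$, so $\lambda=t^2$. The Markov operator
$$\mathsf Pf=K(W\psi f)/(t^2\psi)$$
is unitarily equivalent to $T/t^2$ on $L^2(\mathsf m)$, where $d\mathsf m=W\psi^2e^{-\gamma\rho}d\rho$. It draws $j$ with probability proportional to $\rho^j$ times a function of $j$. It then draws $\rho'$ with density proportional to $\rho'^j$ times a function of $\rho'$. Both steps have monotone likelihood ratios, so $\mathsf P$ preserves nondecreasing functions.

We may assume $\lambda_2>0$. Centered bounded nondecreasing functions span a dense subspace of $1^\perp$. So one of them, $f_0$, has a nonzero projection $f$ on the second eigenspace. Then $f=\lim_k(t^2/\lambda_2)^k\mathsf P^kf_0$ is centered and nondecreasing.

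Pair the equation $K(W\psi f)=\lambda_2\psi f$ with $1-U_1$ and use (4). Since $W$ is bounded below at $s=0$, all integrals converge, and
$$\lambda_2\int f\,\frac{\Psi+\Theta}{\psi}\,d\mathsf m=\int f\,\frac\Psi\psi\,d\mathsf m,\qquad \Theta:=\frac{1-U_1}{W}-\Psi .$$
We have $\Theta(0)=0$, and (4) gives $\Theta'=-(1-U_1)W'/W^2\ge0$. As $\psi$ decreases, $\Theta/\psi$ is nondecreasing and $\Psi/\psi$ is strictly increasing. Chebyshev's association inequality gives $\int f\,\Theta/\psi\,d\mathsf m\ge0$ and $\int f\,\Psi/\psi\,d\mathsf m>0$. Hence $\lambda_2\le1$. ∎

### 2.3 The equation for the means

Let $\mathcal I$ be empty or one of the classes $\mathcal I_i$, and let $\beta\in\mathbb R$. For $i\notin\mathcal I$, define $\mathcal L_i=1-\frac{\alpha_i}tWK$ on $\mathcal H$. For $i\in\mathcal I$, define on $\mathcal H\oplus\mathbb R$
$$\mathcal L_i(m,\zeta)=\Big(m-\tfrac{\alpha_i}tWKm+U_1\zeta,\ \ \tfrac{\mu_i}t\langle U_1,Km\rangle+(\beta-\langle U_0,1\rangle)\zeta\Big).$$
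Put $\Lambda=\max_i\|\mathcal L_i^{-1}\|$ and $\delta=\min(1,\min_i|1-\alpha_i\lambda/t|)$. Off $\mathcal Z_i$, define
$$\mathcal R_i=\big(1-\tfrac{\alpha_i}tWK\big)^{-1},\qquad \Gamma_i=\langle U_0,1\rangle+\tfrac{\mu_i}t\langle U_1,K\mathcal R_iU_1\rangle .$$

**Lemma 8.**

(a) If $\mathcal I=\emptyset$, then $\Lambda\lesssim\delta^{-1}$. If $\mathcal I=\mathcal I_i$, then $\Lambda\lesssim\delta^{-2}(1+|\beta-\Gamma_i|^{-1})$.

(b) Near any point of $\mathcal Z_i$, we have $\Lambda\lesssim1$ for $\mathcal I=\mathcal I_i$ and $\beta=0$. There, $1/\Gamma_i$ equals $1-\alpha_i\lambda/t$ times a continuous positive function.

(c) If $t=1/\alpha_i$ and $s>0$, then $\Gamma_i=s^{-1}\mathbb E[C/(\gamma+C)]$.

*Proof.* (a) We have $\mathcal R_i=1+\frac{\alpha_i}tW^{1/2}(1-\frac{\alpha_i}tT)^{-1}W^{1/2}K$. By Lemma 7, $|\alpha_i\lambda_2/t|\le1/|t|<1$, so $\|\mathcal R_i\|\lesssim\delta^{-1}$. Eliminating $m$ from $\mathcal L_i$ leaves the coefficient $\beta-\Gamma_i$ in front of $\zeta$.

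(b) Let $\chi_0$ be the positive unit top eigenfunction of $T$. Put $\chi=KW^{1/2}\chi_0>0$, so that $KW\chi=\lambda\chi$. Suppose $\mathcal L_i(m,\zeta)=0$ at a point of $\mathcal Z_i$. Pairing the first component with $\chi$ gives $\zeta=0$. Then $m$ is a multiple of $W\chi$, and the second component forces $m=0$.

By the Fredholm alternative, $\mathcal L_i$ is invertible. So is $\mathcal L_j$ for $\alpha_j\ne\alpha_i$. Continuity bounds $\Lambda$ nearby. Finally, the formula for $\mathcal R_i$ gives
$$\Gamma_i=\frac{d(\alpha_i/t)^2\langle U_1,\chi\rangle^2}{1-\alpha_i\lambda/t}+\text{a continuous function}.$$

(c) Here $\alpha_i/t=t^{-2}$, so (4) gives $K\mathcal R_iU_1=(1-t^{-2}KW)^{-1}KU_1=t^2\psi/s$. Therefore
$$s\Gamma_i=\langle sU_0+dU_1\psi,1\rangle=\langle-U_0',1\rangle=\mathbb E[C/(\gamma+C)].\qquad∎$$

## 3. Local structure of the graph

Write $X\prec Y$, or $X=O_\prec(Y)$, if $\mathbb P(|X|>n^\varepsilon Y)=O(n^{-k})$ for all $\varepsilon,k>0$, uniformly in any deterministic parameters. The quantities to which we apply this are polynomially bounded, so the exceptional events are negligible in expectations.

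Let $\mathcal B(u,k)$ be the induced ball of radius $k$, and let $\ell=\lfloor c_0\log n\rfloor$. For small $c_0>0$ the following standard facts hold; compare [BLM, GLM].

- **(L1)** $\deg u\prec1$ and $|\mathcal B(u,3\ell)|\prec n^{0.01}$.
- **(L2)** For $j=1,2$, the ball $\mathcal B(u,3\ell)$ has at least $j$ independent cycles with probability $O(n^{0.1-j})$.
- **(L3)** For $k\le\ell$, on marked trees with at most $n^{0.02}$ vertices, the law of $\mathcal B(u,k)$ has density $1+O(n^{-0.9})$ with respect to $\mathcal T$ cut at depth $k$.
- **(L4)** If $f$ is a bounded function of the marked $\ell$-ball, then $n^{-1}\sum_uf(G,u)-\mathbb Ef(\mathcal T)\prec n^{-0.4}$.

For (L1), dominate the exploration by a binomial branching process and use its moments. For (L2), each edge outside the exploration tree has conditional probability $O(1/n)$. For (L3), direct computation gives density $1+O(m^2/n)$ on trees with $m$ vertices. For (L4), expose the vertices one at a time. By (L1), the martingale differences have $L^p$ norm $O_p(n^{-0.98})$, and Burkholder's inequality applies. The mean is controlled by (L1)–(L3).

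Let $\tilde G_o$ be the tree of non-backtracking walks from $o$. Let $g_o\in\mathbb R^n$ be the push-forward to $G$ of its Green vector $g^{(\ell)}$. Push-forward commutes with $M$.

**Lemma 9.** On the event that $\mathcal B(o,\ell)$ has at most one cycle,
$$\|g_o\|\prec1,\qquad\|Mg_o-e_o\|^2\prec\kappa^\ell,\qquad c_o^{(\ell-1)}-c_o^{(\ell)}\prec\kappa^\ell .$$

*Proof.* By Lemma 6, (L1) and (L3), we have $S_j^{(k)}\prec\kappa^j$ in every ball of radius $k\le\ell$ that is a tree. The same holds in every graph $G-uv$, whose law has density at most $2$ with respect to that of $G$.

Suppose $\mathcal B(o,\ell)$ has one cycle. Let $G_0$ be the union of this cycle and the path from $o$ to it. There are $O(\ell^2)$ non-backtracking walks from $o$ in $G_0$ of length at most $\ell$. A walk that leaves $G_0$ through an edge $uv$ at step $i$ remains in the ball of radius $\ell-i$ around $v$ in $G-uv$. That ball is a tree. Each of the first $i$ steps has weight $z^2\le\kappa$, and degrees are $\prec1$. Hence $S_j^{(\ell)}\prec\kappa^j$ on $\tilde G_o$.

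Each vertex of $G$ has $O(\ell^2)$ preimages within depth $\ell$. Now apply (2). ∎

## 4. Adding one edge

The next lemma is deterministic. Its error is small *relative* to the columns of $F$, however small these are.

**Lemma 10.** Let $N$ and $N'=N+V$ be symmetric matrices, with $V$ supported on $\{u,v\}^2$ and $\|V\|\lesssim1$. For $0<w<1$ put
$$F=e^{-|N|/w},\qquad F'=e^{-|N'|/w},\qquad X=\sum_{a\in\{u,v\}}\big(\|Fe_a\|+\|F'e_a\|\big).$$
Then $\|F-F'\|\lesssim X/w$.

Suppose also that for each $a\in\{o,u,v\}$ there are vectors $g_a,g_a'$ of norm at most $L$, where $L\geq1$, with $\|Ng_a-e_a\|\le w^2$ and $\|N'g'_a-e_a\|\le w^2$. Then
$$\|Fe_o-F'(e_o+Vg_o)\|\lesssim L^2\big(w(\log n)^2X+n^{-10}\big).$$

*Proof.* Let $(x_i,\xi_i)$ and $(y_j,\xi_j')$ be orthonormal eigenpairs of $N$ and $N'$. For any function $f$, with divided difference $f[x,y]$,
$$\|f(N)-f(N')\|_{HS}^2=\sum_{x_i\ne y_j}f[x_i,y_j]^2\,(\xi_i^\top V\xi'_j)^2. \tag{5}$$
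Take $f(x)=e^{-|x|/w}$. For $|x|\le|y|$ we have $|f[x,y]|\le f(x)/w$. Split (5) according to which eigenvalue has smaller modulus. This gives $\|F-F'\|_{HS}\le(\|FV\|_{HS}+\|VF'\|_{HS})/w\lesssim X/w$.

Next let $f_1(x)=xf(x)$ and $f_2(x)=(1+|x|/w)^2f(x)$. We claim that for $|x|\le|y|$,
$$|f_1[x,y]|\le\frac{4w\,f_2(x)}{w+|y|}.$$
If $|y|\le2|x|+w$, use $f_1[x,y]=f(y)+xf[x,y]$. Otherwise $|x-y|\ge(w+|y|)/2$, while $|f_1(x)|$ and $|f_1(y)|$ are at most $(w+|x|)f(x)$. This proves the claim.

The hypothesis gives $\|(w+|N|)^{-1}e_a\|\le2L$, and likewise for $N'$. Also $f_2\lesssim(\log n)^2f+n^{-10}$. So (5) yields
$$\|f_1(N)-f_1(N')\|\lesssim wL\big((\log n)^2X+n^{-10}\big).$$
Finally,
$$Fe_o-F'(e_o+Vg_o)=(f_1(N)-f_1(N'))g_o+(F-F')(e_o-Ng_o).\qquad∎$$

## 5. No spurious eigenvalues

Let $\Phi$ have columns $\varphi_i$, $i\in\mathcal I$, and consider the bordered matrix
$$N=\begin{pmatrix}M&\Phi\\ \Phi^\top&\beta I\end{pmatrix}.$$
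For $\mathcal I=\emptyset$ this is $M$.

**Proposition 11.** There is $\nu_0>0$ such that the following holds whp for each fixed $\nu\in(0,\nu_0]$, with $w=n^{-\nu}$. For all $(t,s)\in\mathcal K$, $|\beta|\le2/w$ and $\mathcal I$ satisfying $\Lambda\le w^{-1/3}$, we have $\|N^{-1}\|\le1/w$.

*Proof.* Choose $\nu_0\le1/30$ with $\kappa^\ell\le n^{-6\nu_0}$ for large $n$. Fix admissible parameters, and put $F=e^{-|N|/w}$ and $\mathcal N=\mathbb E\operatorname{tr}F^2$. We show that $\mathcal N<n^{-1/4}$ for large $n$, uniformly in the parameters.

This suffices. By Markov's inequality, $N$ then has an eigenvalue in $[-2w,2w]$ with probability $O(n^{-1/4})$. The admissible set has a $w^2$-net of size $O(w^{-7})=o(n^{1/4})$. By (L1), moving to the nearest net point changes $N$ by at most $w$.

Suppose therefore that $\mathcal N\ge n^{-1/4}$ along a sequence of $n$ and parameters.

**Step 0: the equations.** In this proof, $C_u,c_u,z_u$ denote the depth-$\ell$ values at the root of $\tilde G_u$. Let $c_{vu}$ be the value $c^{(\ell-1)}$ at its child $v$, so that $C_u=s+\sum_{v\sim u}c_{vu}$. Define vectors
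$$x_u=Fe_u,\qquad b_u=(\gamma+C_u)x_u,\qquad y_{vu}=tx_v-(1-c_{vu})x_u .$$
For $i\in\mathcal I$, let $i^*$ be the corresponding border index and put $\zeta_i=Fe_{i^*}$. For $i\notin\mathcal I$, put $\zeta_i=0$. With $\mathsf r_a=FNe_a$, we have exactly
$$b_u=\sum_{v\sim u}y_{vu}-\sum_k\varphi_k(u)\zeta_k+\mathsf r_u,\qquad F\varphi_i+\beta\zeta_i=\mathsf r_{i^*}\quad(i\in\mathcal I). \tag{6}$$
The residuals satisfy $\mathbb E\sum_a\|\mathsf r_a\|^2=\mathbb E\operatorname{tr}N^2F^2\prec w^2\mathcal N$.

**Step 1: the cavity relations.** For an ordered pair $(u,v)$, a prime denotes evaluation in $G'=G+uv$, which equals $G$ if the edge is present. Put $\mathbb E_2Y=\mathbb E\sum_{u\ne v}p_{uv}Y_{uv}$. This measure has total mass $O(n)$. Independence of the edges gives
$$\mathbb E\sum_u\sum_{v\sim u}Y_{uv}=\mathbb E_2Y'. \tag{7}$$
In particular, bounds of type $\prec$ also hold in $G'$, outside a set of negligible $\mathbb E_2$-measure.

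Let $X$ be as in Lemma 10. We claim that $\mathbb E_2X^2\prec\mathcal N$ and
$$\mathbb E_2\Big[\|y'_{vu}-z_vb_v\|^2+\|b'_u-b_u-z_vb_v\|^2+(C'_u-C_u-c_v)^2X^2\Big]\prec w^2\mathcal N. \tag{8}$$

Call $(u,v)$ *tangled* if $\mathcal B'(u,2\ell)$ has at least two independent cycles. By (7), (L1) and (L2), tangled pairs have measure $\prec n^{-0.9}$. On them we use only that columns of $F$ and $F'$ have norm at most $1$.

For an untangled pair and $o\in\mathcal B'(u,\ell)$, Lemma 9 supplies the vectors needed in Lemma 10, with $L\prec1$. The border adds only $\|\Phi^\top g_a\|\prec n^{-0.49}$ to their residuals. Apply Lemma 10 with $N$ and $N'$ exchanged, first for $o=u,v$ and then for general $o$. Absorbing the term $wX$ gives
$$X\prec\|x_u\|+\|x_v\|+n^{-10},\qquad \|x_o'\|\prec\|x_o\|+\|x_u\|+\|x_v\|+n^{-10}. \tag{9}$$
Hence $\mathbb E_2X^2\prec\mathcal N$.

Let $Z$ be the set of vertices whose $\ell$-ball contains a cycle. By (L4), $|Z|\prec n^{0.6}$. If $o\in Z$, some edge can be deleted while leaving both its ends within distance $\ell$ of $o$. So (7), (9) and (L1) give
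$$\mathbb E\sum_{o\in Z}\|x_o\|^2\le\mathbb E_2\sum_{o:\,u,v\in\mathcal B(o,\ell)}\|x'_o\|^2\prec n^{-0.98}\mathcal N+n^{-0.89}.$$
Call $(u,v)$ *clean* if $u,v\notin Z$ and $\operatorname{dist}_G(u,v)>2\ell+2$. The preceding bounds imply
$$\mathbb E_2[X^2;\text{ not clean}]\prec n^{-0.4}\mathcal N+n^{-0.89}\prec w^2\mathcal N .$$
The integrand of (8) is always $\prec X^2$, so only clean pairs remain.

For a clean pair, $g_u(u)=1/(\gamma+C_u)$ and $g_u(v)=0$. The matrix $V$ has diagonal entries $1$ and off-diagonal entries $-t$. Lemma 10 gives, with errors $O_\prec(wX+n^{-10})$,
$$b_u\approx(t^2+C_u)x'_u-tx'_v,\qquad b_v\approx(t^2+C_v)x_v'-tx_u' .$$
Also $C'_u=C_u+c'_{vu}$, and $c'_{vu}=c_v^{(\ell-1)}=c_v+O_\prec(w)$ by Lemma 9. Multiplying the second relation by $z_v=t/(t^2+C_v)$ gives $y'_{vu}\approx z_vb_v$. Finally,
$$b_u'=(t^2+C_u)x_u'-tx_v'+y'_{vu}\approx b_u+z_vb_v .$$
This proves (8).

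**Step 2: the means.** For $j=0,1,2$, define functions of $\rho$ by
$$m_{ij}=\sum_u\theta_u^j\varphi_i(u)e^{-C_u\rho}b_u,\qquad Q_{ikj}=\sum_u\theta_u^j\varphi_i(u)\varphi_k(u)e^{-C_u\rho}.$$
By (3),
$$t^{-1}Km_{k1}=\sum_v\theta_v\varphi_k(v)e^{-c_v\rho}z_vb_v,\qquad\langle m_{i0},1\rangle=F\varphi_i. \tag{10}$$
The root label of $\mathcal T$ is independent of the weighted tree. So (L4) and Lemma 6 give
$$Q_{ikj}=\mathbf 1_{i=k}U_j+O_\prec((1+\rho)w). \tag{11}$$

Fix $\rho$, $i$ and $j\in\{0,1\}$, and put
$$\Xi=\Xi_{ij}=m_{ij}-\tfrac{\mu_i}tU_{j+1}Km_{i1}+U_j\zeta_i .$$
Each summand has the form $F\xi$ with $\|\xi\|\prec1$, so its mean square is $\prec\mathcal N$. Adding an edge changes $O_\prec(n^{0.01})$ coordinates of $\xi$, each by $O_\prec(n^{-1/2})$. With the first part of Lemma 10, this gives
$$\mathbb E_2\|\Xi'-\Xi\|^2\prec(w^{-2}+n^{0.01})\mathcal N,\qquad\mathbb E_2\|\Xi\|^2\prec n\mathcal N .$$

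Insert (6) into the factor $m_{ij}$ of $\mathbb E[m_{ij}\cdot\Xi]$. The residuals contribute $O_\prec(w\mathcal N)$. The $\zeta$ terms contribute $-\sum_k\mathbb E[Q_{ikj}\zeta_k\cdot\Xi]$. By (7), the edge terms contribute
$$\mathbb E_2\big[\theta_u^j\varphi_i(u)e^{-C'_u\rho}\,y'_{vu}\cdot\Xi'\big].$$
We make two replacements, bounding each error by Cauchy–Schwarz and $|\varphi_i(u)|\lesssim n^{-1/2}$.

- Replacing $\Xi'$ by $\Xi$ costs $O_\prec(n^{-0.4}\mathcal N)$.
- Replacing $e^{-C'_u\rho}y'_{vu}$ by $e^{-(C_u+c_v)\rho}z_vb_v$ costs $O_\prec((1+\rho)w\mathcal N)$, by (8).

Adding the terms $u=v$ costs $O_\prec(\mathcal N/n)$. Since $p_{uv}=\theta_u\theta_v\sum_k\mu_k\varphi_k(u)\varphi_k(v)$, the sum now factorizes. By (10) it equals
$$\sum_k\tfrac{\mu_k}t\,\mathbb E\big[Q_{i,k,j+1}\,Km_{k1}\cdot\Xi\big].$$
Using (11), we conclude that $\mathbb E\|\Xi\|^2\prec(1+\rho)w\mathcal N$.

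Integrate this against $e^{-\gamma\rho}d\rho$. For $i\notin\mathcal I$ we have $\mathcal L_im_{i1}=\Xi_{i1}$. For $i\in\mathcal I$, (6) and (10) give
$$\mathcal L_i(m_{i1},\zeta_i)=\big(\Xi_{i1},\ \mathsf r_{i^*}-\langle\Xi_{i0},1\rangle\big).$$
Inverting $\mathcal L_i$ in each vector coordinate, we obtain
$$\mathbb E\|m_{i1}\|_{\mathcal H}^2+\mathbb E\|\zeta_i\|^2\prec\Lambda^2w\mathcal N\le w^{1/3}\mathcal N. \tag{12}$$

**Step 3: the second moment.** Take $h$ from Lemma 5. It is bounded and Lipschitz. Put
$$\mathcal Q=\mathbb E\sum_u\theta_uh(C_u)\|b_u\|^2 .$$
Then $\mathcal Q\asymp\mathbb E\sum_u\|x_u\|^2=\mathcal N-\sum_i\mathbb E\|\zeta_i\|^2$. So $\mathcal Q\asymp\mathcal N$ by (12).

Substitute (6) for one factor $b_u$. The residuals and the $\zeta$ terms contribute $O_\prec(w^{1/6}\mathcal N)$. By (7) and (8),
$$\mathcal Q=\mathbb E\sum_{u,v}p_{uv}\theta_uh(C_u+c_v)\big(z_v^2\|b_v\|^2+z_v\,b_u\cdot b_v\big)+O_\prec(w^{1/6}\mathcal N).$$

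For the first term, note that
$$\sum_up_{uv}\theta_uh(C_u+c_v)=\theta_v\sum_k\mu_k\phi_k(\sigma_v)\langle Q_{1k2}e^{-c_v\rho},\omega\rangle .$$
By (11), the first term is therefore $\mathbb E\sum_v\theta_v\,\mathcal Sh(C_v)\|b_v\|^2+O_\prec(w\mathcal N)$. Lemma 5 bounds this by $\kappa\mathcal Q+O_\prec(w\mathcal N)$.

By (10), the second term equals
$$\sum_k\tfrac{\mu_k}t\,\mathbb E\int m_{k2}\cdot Km_{k1}\ \omega\,e^{-\gamma\rho}d\rho .$$
This is $O_\prec(w^{1/6}\mathcal N)$, by (12) and $\mathbb E\|m_{k2}\|_{\mathcal H}^2\prec\mathcal N$.

Hence $(1-\kappa)\mathcal Q\prec w^{1/6}\mathcal N$, which contradicts $\mathcal Q\asymp\mathcal N$. ∎

## 6. Proofs of Theorems 1 and 2 and Corollary 3

All statements in this section hold whp. We enlarge $\mathcal K$ to contain the compact parameter sets used.

### 6.1 A priori bounds

By a first moment bound, there is a constant $k_0$ such that no vertex set $S$ spans more than $k_0|S|$ edges. By Hall's theorem, $G$ has an orientation with out-degrees at most $k_0$. Apply $x_u^2+x_v^2-2tx_ux_v\ge-\gamma x_u^2$ to each edge $u\to v$. This gives the first of the following bounds, and the second follows from the first at $2t$:
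$$D-tA\succeq-k_0\gamma I,\qquad \pm A\preceq D=2H(t)-H(2t)+(2t^2+1)I\preceq2H(t)+O(1)I. \tag{13}$$
By (L1) and (L2), the row sums of $B^\ell$ are at most $n^{0.02}$. So the spectral radius of $B$ is $O(1)$.

### 6.2 The resolvent

Put $\eta=n^{-\nu_0/10}$. For all $(t,s)\in\mathcal K$ with $\delta\ge\eta$,
$$M\text{ is invertible},\qquad\|\Phi_i^\top M^{-1}\Phi_i-\Gamma_iI\|\le\eta. \tag{14}$$
Indeed, Proposition 11 with $\nu=\nu_0$ and $\mathcal I=\emptyset$ gives $\|M^{-1}\|\le1/w$. So every eigenvalue $\beta$ of $\Phi_i^\top M^{-1}\Phi_i$ satisfies $|\beta|\le2/w$. For this $\beta$ and $\mathcal I=\mathcal I_i$, the matrix $N$ is singular. If $|\beta-\Gamma_i|>\eta$, Lemma 8(a) would give $\Lambda\lesssim\eta^{-3}=o(w^{-1/3})$, contradicting Proposition 11.

### 6.3 Near a singular point

Fix $(t_*,s_*)\in\mathcal Z_i$. Take $\mathcal I=\mathcal I_i$ and $\beta=0$, and let $m=|\mathcal I_i|$. By Lemma 8(b) and Proposition 11, $\|N^{-1}\|\le n^\nu$ on a fixed neighbourhood of this point in $\mathcal P$, for any fixed $\nu>0$.

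Write the last $m$ columns of $N^{-1}$ as $\binom{Y}{-\Sigma}$. Block linear algebra gives
$$\Phi^\top Y=I,\qquad \ker M=Y\ker\Sigma,\qquad\det M=\det N\det(-\Sigma),\qquad\partial_s\Sigma=Y^\top Y\succ0 .$$
In particular, a null vector $x=Y\xi$ of $M$ has
$$\mathrm{ov}_i(x)=\|\xi\|^2/\big(\xi^\top(\partial_s\Sigma)\xi\big). \tag{15}$$
When $M$ is invertible, $\Sigma=(\Phi^\top M^{-1}\Phi)^{-1}$. Shrink the neighbourhood so that $|\Gamma_i|\ge1$ on it. Then (14) gives
$$\Sigma=\Gamma_i^{-1}I+O(\eta)\qquad\text{whenever }\delta\ge\eta. \tag{16}$$

**Case $s_*>0$.** Fix a small $\varepsilon>0$ and take $t$ close enough to $t_*$. By (16) and Lemma 8(b), $\Sigma$ is negative definite at $s_*-\varepsilon$ and positive definite at $s_*+\varepsilon$. It increases strictly in $s$. So $H(t)$ has exactly $m$ eigenvalues within $\varepsilon$ of $-s_*$.

Invertibility of $N$ means that the compression of $M$ to $\Phi^\perp$ is invertible. This holds for all $|s-s_*|\le2\varepsilon$, so the inverse of the compression has norm at most $1/\varepsilon$ for $|s-s_*|\le\varepsilon$. That inverse is the upper left block of $N^{-1}$, whence $\|\partial_sY\xi\|\le\|Y\xi\|/\varepsilon$.

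Thus $\|Y\xi\|$ varies by a factor of at most $e^2$ over this interval. The integral of $\|Y\xi\|^2$ over the interval is an increment of $\xi^\top\Sigma\xi$, which is $O(\|\xi\|^2)$ by (16). So $\|Y\|=O(1)$, and (15) bounds the overlap below.

**Case $s_*=0$.** Since $\lambda(t,0)=\min(t^2,\bar d)$, these points are exactly the limits listed in Theorem 1. The function $1-\alpha_i\lambda(t,0)/t$ has a simple zero at $t_*$. By Lemma 8(b),
$$\Gamma_i(t,0)^{-1}=(b+o(1))(t-t_*)\quad\text{as }t\to t_*,$$
for some $b\ne0$.

Put $\eta_1=\sqrt\eta$, and choose $\nu$ so small that $n^{5\nu}\eta_1\to0$. The second derivatives of $N^{-1}$ in $(t,s)$ are $O(n^{5\nu})$. So the first derivatives of $\Sigma$ vary by $o(1)$ on the box $|t-t_*|\le\eta_1$, $0\le s\le\eta_1$. By (16),
$$\Sigma(t_*\pm\eta_1,0)=\pm b\eta_1I+o(\eta_1).$$
Hence $\partial_t\Sigma=bI+o(1)$ on the box, and $\Sigma(t_*,0)=o(\eta_1)$.

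Each of the $m$ analytic eigenvalue branches of $\Sigma(t,0)$ therefore has exactly one zero in $|t-t_*|\le\eta_1$, and this zero is simple. So $\det H(t)$ has exactly $m$ real zeros there, counted with multiplicity.

If $t_*=1/\alpha_i$, Lemma 8(c) gives $\Gamma_i(t_*,\eta_1)^{-1}=(1+o(1))\eta_1/q_i$. By Lemma 8(b), $\delta\asymp\eta_1$ at this point, so (16) applies. Therefore $\partial_s\Sigma=q_i^{-1}I+o(1)$ on the box. By (15), the overlap tends to $q_i$.

### 6.4 Conclusion

*Proof of Theorem 1.* Only bounded $t$ matter, by §6.1. In the stated range, at distance at least $\eta_1$ from the listed points, we have $\delta(t,0)\gtrsim\eta_1$. There $H(t)$ is invertible by (14). The case $s_*=0$ above and the Ihara–Bass formula complete the proof. ∎

*Proof of Theorem 2.* (a) Fix $(t,s)$. By (13), the eigenvalues of $H(t)$ are bounded below. By (14), those below $-s$ lie near points $-s_*$ with $(t,s_*)\in\mathcal Z_i$. By §6.3, each such point carries $|\mathcal I_i|$ eigenvalues. By Lemma 7, such an $s_*>s$ exists exactly when $\alpha_i\lambda(t,s)/t>1$, and it is then unique. The count is locally constant by (14), so compactness gives uniformity.

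(b) The lower bound was proved in §6.3. Now let $(t,s)\notin\mathcal Z_i$ and $\|x\|=1$. By (13), there is $M_+=M+O(1)I\succeq I$ with $\pm A\preceq D\preceq2M_+$. Since $Mx=o(1)Ax+o(1)x$, we get $x^\top M_+x=O(1)$, and then
$$x^\top Dx=O(1),\qquad\|M_+^{-1/2}Mx\|\to0. \tag{17}$$
So for each $\varepsilon>0$, the vector $x$ lies within $o(1)$ of the spectral subspace of $M$ for $[-\varepsilon/2,\varepsilon/2]$.

Choose $\varepsilon_0$ so that no curve $\mathcal Z_j$ meets $\{t\}\times(s,s+2\varepsilon_0]$, and let $\varepsilon<\varepsilon_0$. By (14), $M$ has no eigenvalue in $[-2\varepsilon_0,-\varepsilon/2]$. Also $\varphi_j^\top(M+\varepsilon)^{-1}\varphi_j=O(1)$ for $j\in\mathcal I_i$, with a bound independent of $\varepsilon$. The negative terms in the spectral expansion of this quantity total $O(1/\varepsilon_0)$. Hence the spectral mass of $\varphi_j$ on $[-\varepsilon/2,\varepsilon/2]$ is $O(\varepsilon)$. Let $\varepsilon\to0$. ∎

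*Proof of Corollary 3.* On the arc $s=t_\tau^2-t^2$, $1<|t|\le t_\tau$, we have $M=D+\tau I-tA$. Its kernel is the eigenspace of $L_\tau$ for $1/t$. Its negative eigenvalues count the eigenvalues of $tL_\tau$ above $1$.

On this arc, (1) reads
$$t^2+C_u=t_\tau^2+\sum_{v}\Big(1-\frac{t^2}{t^2+C_v}\Big).$$
By induction on the depth, $t^2+C$ is nonincreasing in $|t|$. The symmetric kernel of $T/t^2$ is
$$\sum_j\frac{(t^2\rho\rho')^j}{j!^2}\sqrt{\tilde W(\rho)\tilde W(\rho')},\qquad\tilde W=d\,\mathbb E[\theta^2e^{-(1+t^2+C)\rho}],$$
so it is nondecreasing in $|t|$. Thus $\lambda/|t|$ increases strictly along the arc, up to $\min(t_\tau,\bar d/t_\tau)$.

For $|t|$ near $1$, (13) gives $M\succ0$. By Theorem 2(a), the arc therefore crosses $\mathcal Z_i$ at some $1<|t|<t_\tau$ exactly when $|\alpha_i|\min(t_\tau,\bar d/t_\tau)>1$, and then only once. Theorem 2 gives the outliers and their overlaps.

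For each $j$, the graph has linearly many components that are stars with $j$ leaves. They give eigenvalues $\pm t_\tau^{-1}\sqrt{j/(j+\tau)}$. So the remaining extreme eigenvalues tend to $\pm1/t_\tau$. The converse now follows from Theorem 2(b). ∎

## 7. Proof of Theorem 4

Take $t=1/\alpha_i$, $s=0$ and $H=H(t)$. Let $\phi$ be a $\pi$-unit vector in the span of the $\phi_j$, $j\in\mathcal I_i$, and put $f_u=\phi(\sigma_u)$. We split $f$ into a part of mean square close to $q_i$ and a short-range noise that eigenvectors cannot detect.

Given the unlabelled tree, $\mathbb E[f_uf_v]=\Omega_{uv}:=\alpha_i^{\operatorname{dist}(u,v)}$. A direct computation gives $H\Omega=\gamma I$. Let $g_u$ be the depth-$k$ Green vector of the tree rerooted at $u$, and put $\xi_u=g_u^\top Hf$. Then, conditionally on the tree,
$$\mathbb E[\xi_u\xi_v]=\gamma\,g_u^\top Hg_v,\qquad\mathbb E[\xi_u^2]=\mathbb E[\xi_uf_u]=\gamma g_u(u)\le1 .$$
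Therefore
$$\mathbb E(f_o-\xi_o)^2=\mathbb E\frac{C^{(k)}}{\gamma+C^{(k)}}\longrightarrow q_i\quad\text{as }k\to\infty .$$

Fix $\varepsilon>0$. Let $\bar\xi_u=\xi_u$ if $\mathcal B(u,2k)$ is a tree with at most $\Delta$ vertices, and $\bar\xi_u=0$ otherwise. This also defines $\bar\xi$ on $G$. For large fixed $k$ and $\Delta$, (L4) gives $n^{-1}\|f-\bar\xi\|^2\le q_i+\varepsilon$ whp.

On $\mathcal T$, the conditional second-moment matrix of $\bar\xi$ has entries bounded by $1$, with at most $\Delta$ nonzero entries per row. So its norm is at most $\Delta$. Let $\varrho_L$ be the limiting eigenvalue distribution of $L$, which is the expected spectral measure of $L(\mathcal T)$ at the root. For any polynomial $p$, local convergence gives
$$n^{-1}\|p(L)J^\top\bar\xi\|^2\to\mathbb E\big(\bar\xi\cdot Jp(L)e_o\big)^2\lesssim\Delta\int p^2\,d\varrho_L .$$
The local function averaged here is bounded by a constant times the size of a fixed ball, so it is uniformly integrable.

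Since $\varrho_L$ has compact support and no atom at $E_0$, we can make the last integral arbitrarily small with $p(E_0)=1$. As $\|p(L)y-y\|\to0$, it follows that $n^{-1/2}\,\bar\xi\cdot Jy\to0$. Thus
$$n^{-1/2}|f\cdot Jy|\le\sqrt{q_i+\varepsilon}\,\|Jy\|+o(1).$$
Taking a finite net of vectors $\phi$ proves the first assertion.

Now let $x$ and $(t,s)$ be as in Theorem 2(b). Take $J=(D+\gamma+s)^{-1/2}$, $L=JAJ$, $E_0=1/t$, and $y$ proportional to $J^{-1}x$. Then $\|(L-E_0)y\|\to0$. The derivation of (17) applies at every point of $\mathcal P$, so $\|Jy\|$ is bounded below.

It remains to check that $E_0$ is not an atom. An $\ell^2$ eigenvector $y$ of $L(\mathcal T)$ for $E_0$ gives $x=Jy\in\ell^2$ with $Mx=0$. Then $x_o=(e_o-Mg^{(k)})\cdot x$, which tends to $0$ almost surely by (2) and Lemma 6. So the eigenspace is orthogonal to $e_o$.

Finally, let $\theta\equiv1$, $t=1/\alpha_i$ and $s=0$. The Rayleigh quotient of $K^{1/2}WK^{1/2}$ at the constant function is $\gamma\langle W,1\rangle=d(1-q_i)$. The constant function is not an eigenfunction, because $W$ is not constant. Hence $d(1-q_i)<\lambda=t^2$, that is, $q_i>1-d/\mu_i^2$. ∎
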